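\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\title{\vspace{-1cm}Finite-time blow-up of strong solutions of the Doi model with viscous stress}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional Doi model for rigid rods, with rotational diffusion and without spatial diffusion. For every positive value of the viscous stress parameter we construct an unforced strong solution which blows up in finite time. The concentration of rods is uniform. The data belong to $W^{2,r}\times W^{1,r}$ for some $r>2$ and are smooth away from one point. Without the viscous stress, solutions of this regularity are known to be global. The main ingredient is a closed curve of deformations along which thin shear layers grow exponentially and reproduce the motion that amplifies them.
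\end{abstract}

\section{Introduction}

The Doi model \cite{DE} describes a dilute suspension of rigid rod-like molecules. On $\T^2=(\mathbb{R}/2\pi\mathbb{Z})^2$ it reads
\begin{equation}
\begin{gathered}
\partial_t u+u\cdot\nabla u+\nabla p=\Delta u+\dv(\sigma_E+\sigma_V),\qquad \dv u=0,\\
\partial_t f+u\cdot\nabla f+\partial_\theta\big((m^\perp\cdot(\nabla u)m)f\big)=k\,\partial_\theta^2f+\nu\Delta f,\\
\sigma_E=2\int\big(m\otimes m-\tfrac12I\big)f\,d\theta,\qquad
\sigma_V=\eta\int(m\cdot(\nabla u)m)\,m\otimes m\,f\,d\theta .
\end{gathered}\tag{Doi}\label{Doi}
\end{equation}
Here $f(x,\theta,t)$ is the density of rods with direction $m=(\cos\theta,\sin\theta)$, $(\nabla u)_{jl}=\partial_lu_j$, and $k>0$. The elastic stress $\sigma_E$ is bounded. The viscous stress $\sigma_V$ has the same order as the Newtonian stress.

There are two large-data regularity theorems. Constantin and Masmoudi \cite{CM} treat $\eta=\nu=0$ in the whole plane, with $f_0\in W^{1,r}$ for any $r>2$. La \cite{La} treats every $\eta>0$ when $\nu>0$. The model normally used in applications has $\eta>0$ and $\nu=0$. For it Lions and Masmoudi \cite{LM} constructed global weak solutions, and it has remained open whether strong solutions are global. We show that they are not, for any $\eta>0$. From now on $\nu=0$.

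\paragraph{Notion of the solution.} We use a class modelled on that of \cite{CM}.
\begin{definition}
Let $r>2$. A solution of \eqref{Doi} with $f\ge0$ is strong on $[0,T)$ if, for every $T'<T$,
$$u\in L^\infty(0,T';L^2)\cap L^2(0,T';W^{2,r}),\qquad f\in L^\infty\big(0,T';W^{1,r}(\T^2;H^2(\mathbb{S}^1))\big).$$
\end{definition}
A strong solution has $\nabla u\in L^2(0,T';L^\infty)$. We write $D$ for the symmetric part of $\nabla u$.

\begin{theorem}\label{Main}
Let $\eta,k,\epsilon_0>0$ and $\nu=0$. There are $r>2$, $T\in(0,\epsilon_0)$, a divergence-free $u_0\in W^{2,r}(\T^2)$, and a positive $f_0$ with $f_0\in W^{1,r}(\T^2;C^l(\mathbb{S}^1))$ for all $l$, with the following properties.
\begin{enumerate}
\item The data are smooth for $x\neq0$, and $\int f_0\,d\theta\equiv1$.
\item There is a unique strong solution of \eqref{Doi} on $[0,T)$ with these data.
\item $|u|\le\epsilon_0$ and $|f-\frac1{2\pi}|\le\epsilon_0$ on $[0,T)$.
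\item For some $c_*,C>0$ and all $t<T$,
$$\int_0^t|D(0,s)|\,ds\ \ge\ c_*\log\frac1{T-t}-C .$$
\end{enumerate}
In particular the solution has no strong continuation beyond $T$.
\end{theorem}

The concentration $\int f\,d\theta$ equals $1$ at all times, so the singularity comes from orientation alone. The three-dimensional model also blows up (Corollary \ref{3D}). Our exponent $r$ is close to $2$, and we do not prove blow-up from $C^\infty$ data.

The mechanism is as follows. A small perturbation of the viscosity at scale $2^{-i}$ changes the strain at smaller scales by a factor $1+O(\eps)$. Blow-up needs infinitely many such factors, whereas H\"older data contain exponentially small perturbations. These must therefore grow exponentially in $i$. Rods held along a compressed direction would give such growth, but rotational diffusion destroys that state. We use instead a deformation which circles a small loop infinitely often. Each turn amplifies the finer layers, and each amplified layer adds further turns. Section \ref{Model} finds the loop and proves its stability in a reduced model. Section \ref{Apriori} shows that \eqref{Doi} follows this model, and Section \ref{Constr} selects the data by a degree argument.

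\paragraph{Previous works.} For the model without viscous stress see also \cite{CS,OT}. With viscous stress, Zhang and Zhang \cite{ZZ} proved local and small-data results for small $\eta$, and Duerinckx et al.\ \cite{DEGH} studied well-posedness and hydrodynamic limits for $\nu>0$. For the related problem of a transported scalar viscosity, global results under smallness conditions are in \cite{AZ,LZ}.

We borrow several ideas. Accumulating a weak effect over many scales, at the price of a small H\"older exponent, is due to Elgindi \cite{El}. Singularities built from nested layers are due to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZZ}. Amplifying oscillatory layers with prescribed terminal size is the method of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. That method has recently reached smooth unforced data for the Euler and porous media equations \cite{Dai,Zh}. There each layer is far stronger than its predecessor, which a bounded viscosity does not allow. Amplitude equations for short waves go back to \cite{FV,LH}. The comparison of the top growth rate with twice the rate of the chosen mode is familiar from \cite{GS}.

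\section{A reduced model for the layers}\label{Model}

\subsection{Geometry of the viscous stress}

For a probability density $g$ on $\mathbb{S}^1$ and a trace-free matrix $A$ with symmetric part $D$, define the symmetric trace-free matrices $\M(g)A$ and $S(g,A)=\M(g)A+\sigma_E(g)$ by
$$\M(g)A:\tilde A=2D:\tilde A+\eta\int(m\cdot Am)(m\cdot\tilde Am)\,g\,d\theta\qquad(\operatorname{tr}\tilde A=0).$$
After a change of pressure, the right side of the momentum equation is $\dv S(f,\nabla u)$.

Identify $\mathbb{R}^2$ with $\mathbb{C}$. Write $\Phi\in SL_2(\mathbb{R})$ as $\Phi\zeta=\Phi_+\zeta+\Phi_-\bar\zeta$, and put $Z(\Phi)=-\Phi_-/\Phi_+$. Then $|Z|<1$ and
$$|\Phi e^{\ii\theta}|^2=|e^{2\ii\theta}-Z|^2/(1-|Z|^2).$$
Let $\Phi_*$ be the push-forward of densities under $m\mapsto\Phi m/|\Phi m|$, and fix a density $g^0$. If $\Phi'=A\Phi$ and $m$ is the direction of $\Phi e^{\ii\theta}$, then $m\cdot Am=(\log|\Phi e^{\ii\theta}|)'$. This gives $\M(\Phi_*g^0)A:A=\mu_0\,\g(Z',Z')$, where
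\begin{equation}
\g=\frac{4\big(|dZ|^2+\lambda\re(\bar Q\,dZ^2)\big)}{(1-|Z|^2)^2},\qquad
Q(Z)=\int\Big(\frac{e^{2\ii\theta}-Z}{1-\bar Ze^{2\ii\theta}}\Big)^2g^0\,d\theta, \tag{Metric}\label{Metric}
\end{equation}
$\mu_0=1+\eta/8$ and $\lambda=\eta/(8+\eta)$.

Let $e_\alpha=(\cos\alpha,\sin\alpha)$, $b=e^{2\ii\alpha}$ and $N_\alpha=e_\alpha\otimes e_\alpha^\perp$. The shear $\Phi\mapsto\Phi e^{\Gamma N_\alpha}$ moves $Z$ along the hyperbolic Killing field
$$X_\alpha(Z)=-\tfrac\ii2\,\bar b\,(b-Z)^2,$$
and adds $\Gamma'\,\mathsf N_\alpha$ to $A$, where $\mathsf N_\alpha=\Phi N_\alpha\Phi^{-1}$. In a flow made of parallel shear layers, the traction $\M A:\mathsf N_\alpha=\mu_0\g(Z',X_\alpha)$ is the same in all layers. Linearizing this condition gives
\begin{equation}
\Gamma'=\omega_\alpha(Z')\,\Gamma,\qquad \omega_\alpha=-\frac{(\mathcal L_{X_\alpha}\g)(\cdot,X_\alpha)}{\g(X_\alpha,X_\alpha)}, \tag{Layer}\label{Layer}
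\end{equation}
where $\mathcal L$ is the Lie derivative. Layers can grow along closed loops because the one-form $\omega_\alpha$ is not closed.

\subsection{A periodic orbit}

For small $\rho>0$ we take
$$\beta=\rho^{3/2},\qquad g^0=\frac1{2\pi}\Big(1+\beta\sin6\theta-\frac\beta{50}\sin4\theta\Big).$$
We abbreviate $X_j=X_{\alpha_j}$, $\omega_j=\omega_{\alpha_j}$ and $b_j=e^{2\ii\alpha_j}$.

\begin{proposition}\label{Loop}
If $\rho$ is small, there are angles $\alpha_1,\dots,\alpha_4$ distinct modulo $\pi$, a number $c>0$, a smooth simple closed curve $\gamma:\mathbb{R}/c\mathbb{Z}\to\{|Z|<3\rho/2\}$ and $c$-periodic functions $\kappa_j$ such that:
\begin{enumerate}
\item[(a)] $\gamma'=\sum\kappa_jX_j(\gamma)\ne0$, $\ \kappa_j'=(\omega_j(\gamma')-1)\kappa_j$, and $\oint_\gamma\omega_j=c$;
\item[(b)] $\oint_\gamma\omega_\alpha<1.2\,c$ for every $\alpha$;
\item[(c)] the linear system $\xi'=\mathcal B\xi$, with $\mathcal B\xi=\sum\kappa_j(\omega_j(\xi)X_j+\xi\cdot\nabla X_j)(\gamma)$, has the solution $e^\tau\gamma'(\tau)$, and its other Floquet multiplier is $e^{\bb c}$ with $\bb<1$.
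\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Expansion of $\omega_\alpha$.} The nonzero moments $g_l=\int e^{2\ii l\theta}g^0$ with $l\geq1$ are $g_2=-\ii\beta/100$ and $g_3=\ii\beta/2$. Hence
$$Q=Z^2+g_2+2g_3\bar Z-4g_2|Z|^2+O(\beta|Z|^3).$$
Let $\partial=\partial_Z$ and $X=X_0$. By \eqref{Metric} and \eqref{Layer},
$$\omega_0=\frac{-\lambda\re(W\,dZ)}{1+\lambda\re(\bar QX/\bar X)},\qquad
W=\bar\partial\bar Q-\frac{(1-Z)^2}{(1-\bar Z)^2}\,\partial\bar Q+\frac{2(2-Z-\bar Z)}{(1-\bar Z)^2}\,\bar Q .$$
Thus $W(0)=4\bar g_2-2\bar g_3$, $\ \bar\partial W(0)=2+10\bar g_2-4\bar g_3$ and $\partial W(0)=O(\beta)$. A general $\alpha$ is reduced to $\alpha=0$ by a rotation, which replaces $g_l$ by $g_l\bar b^l$. We obtain
\begin{equation}
\begin{gathered}
\omega_\alpha=\omega_\alpha^0-\lambda\,d|Z|^2+O(\beta|Z|+|Z|^2),\qquad \omega_\alpha^0=O(\beta)\text{ a constant form},\\
\omega^0_\alpha(X_\alpha(0))=\lambda\beta\,\mathsf u(\alpha)+O(\beta^2),\qquad d\omega_\alpha(0)=\big(4\lambda\beta\,\mathsf c(\alpha)+O(\beta^2)\big)\,d\re Z\wedge d\im Z,
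\end{gathered}\tag{Exp}\label{Exp}
\end{equation}
where
\begin{align*}
\mathsf u(\alpha)&=\beta^{-1}\im(2g_2\bar b^2-g_3\bar b^3)=-\tfrac12\cos6\alpha-\tfrac1{50}\cos4\alpha,\\
\mathsf c(\alpha)&=\beta^{-1}\im(2g_3\bar b^3-5g_2\bar b^2)=\cos6\alpha+\tfrac1{20}\cos4\alpha .
\end{align*}

\emph{Closing the orbit.} The equation $\mathsf c=9/10$ is a cubic in $\cos2\alpha$. Evaluating at $\pm1,\pm\frac12$ shows that it has three simple roots in $(-1,1)$. Let $\alpha_1^*,\alpha_2^*,\alpha_3^*$ realize these roots, and let $\alpha_4^*=-\alpha_1^*$. At these angles $\mathsf c'\neq0$ and $\mathsf u=-\frac9{20}+\frac1{200}\cos4\alpha$. So the functions $1,\cos2\alpha,\sin2\alpha,\mathsf u$ are linearly independent on them. For $(\alpha_1,\dots,\alpha_4,\varpi)$ in a small fixed cube around $(\alpha^*,0)$ we can therefore define real $\Gamma_j^0$ by
$$\sum\Gamma_j^0=2,\qquad\sum\Gamma_j^0b_j=0,\qquad\sum\Gamma_j^0\mathsf u(\alpha_j)=\varpi .$$
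Then $\sum\Gamma^0_jX_j=2\ii Z$. Consider
\begin{equation}
\dot Z=\sum\Gamma_jX_j(Z),\qquad\dot\Gamma_j=\omega_j(\dot Z)\Gamma_j,\qquad Z(0)=\rho,\quad\Gamma_j(0)=\Gamma_j^0, \tag{ODE}\label{ODE}
\end{equation}
with independent variable $s$. For $s\le2\pi$, \eqref{Exp} and a continuity argument give
\begin{gather*}
\textstyle\int_0^s\omega_j(\dot Z)=-\lambda(|Z|^2-\rho^2)+\omega_j^0(Z-\rho)+O(\rho^3),\\
\dot Z=2\ii Z+\sum\Gamma_j^0\,\omega_j^0(Z-\rho)\,X_j(0)+O(\rho^3).
\end{gather*}
Hence $Z=\rho e^{2\ii s}+O(\beta\rho)$ in $C^1$. The orbit returns to the positive axis at $s_1=\pi+O(\beta)$. Integrating $2\re(\bar Z\dot Z)$, we find
$$|Z(s_1)|^2-\rho^2=\pi\rho^2\big(\lambda\beta\varpi+O(\rho^2)\big).$$
Close the orbit by a radial segment. The enclosed region differs from the disc $|Z|<\rho$ by an area $O(\beta\rho^2)$, so Stokes' theorem gives
\begin{equation}
\oint\omega_\alpha=4\pi\rho^2\big(\lambda\beta\,\mathsf c(\alpha)+O(\rho^2)\big). \tag{Gain}\label{Gain}
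\end{equation}
Put $c=\frac{18}5\pi\lambda\beta\rho^2$, and impose the five equations $|Z(s_1)|=\rho$ and $\oint\omega_j=c$. After division by constant multiples of $\beta\rho^2$, they converge uniformly as $\rho\to0$ to $\varpi=0$ and $\mathsf c(\alpha_j)=9/10$. By the Poincar\'e--Miranda theorem they have a solution in the cube, and every such solution is $(\alpha^*,0)+o(1)$.

Now $Z(s_1)=Z(0)$ and $\Gamma_j(s_1)=e^c\Gamma_j^0$. The system \eqref{ODE} is invariant under $(Z,\Gamma)(s)\mapsto(Z,e^c\Gamma)(e^cs)$. So the orbit repeats the same loop, each turn taking $e^{-c}$ times as long as the previous one, up to $s_*=s_1/(1-e^{-c})$. Setting $\tau=-\log(1-s/s_*)$ and $\kappa_j=s_*e^{-\tau}\Gamma_j$ gives (a). Since $\max\mathsf c=\frac76\cdot\frac9{10}$, \eqref{Gain} gives (b).

\emph{The second multiplier.} Differentiating $e^\tau\gamma'=\sum e^\tau\kappa_jX_j$ shows that it solves $\xi'=\mathcal B\xi$. Let $(L_{ll'})$ be the matrix of $\mathcal L_{X_j}\g$ in a $\g$-orthonormal frame whose first vector is parallel to $X_j$. If $\xi$ makes the $\g$-angle $\psi$ with $X_j$, then by \eqref{Layer} the $j$-th term of $\mathcal B$ contributes
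$$\tfrac12\kappa_j(L_{22}\sin^2\psi-L_{11}\cos^2\psi)$$
to $(\log|\xi|_\g)'$. Moreover $L_{11}+L_{22}=X_j\log(1-\lambda^2|Q|^2)$, because $X_j$ preserves hyperbolic area. The growth rate of $\g$-area is the sum of the rates of the tangent and of the normal. Therefore
$$(\bb-1)c=\frac12\int_0^{s_1}\sum\Gamma_j\,X_j\big(\log(1-\lambda^2|Q|^2)\big)\cos2\psi_j\,ds,$$
where $\psi_j$ is the $\g$-angle between $\dot Z$ and $X_j$. On the orbit, $\nabla|Q|^2=O(\beta\rho)$ and $\nabla^2|Q|^2=O(\beta)$. Up to an error $O(\beta^2\rho)=O(\rho^4)$, we may thus replace the logarithm by $-\lambda^2|Q|^2$, $\Gamma_j$ by $\Gamma_j^0$, the angle by the Euclidean one, and the orbit by $Z=\rho e^{2\ii s}$, $0\le s\le\pi$. On this circle
$$X_j(|Q|^2)\cos2\psi_j=-\re\Big(\frac{X_j^2}{\bar X_j}\frac{\bar Z}Z\,\partial|Q|^2\Big)-\re\Big(X_j\frac{\bar Z}Z\,\bar\partial|Q|^2\Big).$$
The last terms, summed with weights $\Gamma_j^0$, give $\frac12\frac d{ds}|Q|^2$, which integrates to zero. For the others we use
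\begin{gather*}
X_j^2/\bar X_j=\tfrac\ii2\big(b_j^3-4b_j^2Z+2b_j^4\bar Z\big)+O(\rho^2),\\
\partial|Q|^2=\partial|Q|^2(0)+2\bar g_2Z+6\bar g_3Z^2+2Z\bar Z^2+O(\rho^4),\qquad\partial|Q|^2(0)=O(\beta^2).
\end{gather*}
Only the $Z^2$ terms of the product survive the integration. With $Y_l=\sum\Gamma_j^0\im(g_l\bar b_j^l)$ we get
$$(\bb-1)c=\tfrac\pi2\lambda^2\rho^2(3Y_3-4Y_2)+O(\rho^4).$$
Finally $2Y_2-Y_3=\beta\varpi=o(\beta)$ and $2Y_3-5Y_2=\beta\sum\Gamma_j^0\mathsf c(\alpha_j)=\frac95\beta+o(\beta)$. So $3Y_3-4Y_2=-\frac{18}5\beta+o(\beta)$, and $\bb=1-\lambda/2+o(1)<1$.
\end{proof}

We fix $\rho$ so small that Proposition \ref{Loop} holds. Two more smallness conditions on $\rho$ appear later, in Lemma \ref{Inertia} and in item 3 of Theorem \ref{Main}. They depend only on $\eta$ and $\epsilon_0$.

\subsection{Stability of the orbit}

Take tubular coordinates $(\tau,n)$ around $\gamma=\{n=0\}$. By (c), $\mathcal B\partial_\tau=\partial_\tau$. After multiplying $n$ by a positive periodic function of $\tau$, we also have $dn(\mathcal B\partial_n)\equiv\bb$. The matrices $N_{\alpha_j}$ span $\mathfrak{sl}_2$, so the $X_j$ span every tangent plane. We can therefore extend the $\kappa_j$ smoothly to the tube so that
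$$\sum\kappa_jX_j=\partial_\tau-n\partial_n .$$

For a $C^1$ path $Z(t)$, $0\le t\le T$, in the tube, lift $\tau$ to $\mathbb{R}$ and put
$$v=\tau',\qquad q=n'/v,\qquad L(t)=\tau(T)-\tau(t).$$
Call the path \emph{admissible} if $v>0$ and $|n|,|q|\le\delta$, where $\delta$ is a small constant. For such a path, Stokes' theorem gives
\begin{equation}
\int_s^t\omega_\alpha(Z')=(c_\alpha+O(\delta))(\tau(t)-\tau(s))+O(1),\qquad c_\alpha=\frac1c\oint_\gamma\omega_\alpha<1.2,\quad c_{\alpha_j}=1. \tag{Rate}\label{Rate}
\end{equation}
Four layers that solve \eqref{Layer}, with terminal amplitudes $\eps\kappa_j(Z(T))$, displace the path by $\eps V[Z]$, where
$$V[Z](t)=\sum\kappa_j(Z(T))\exp\Big(-\int_t^T\omega_j(Z')\Big)X_j(Z(t)).$$

\begin{proposition}\label{Stab}
If $\delta$ is small, there is $\delta_1\in(0,\delta)$ such that the following holds for all $\eps\le\delta_1$ and all $T$. Let $Z_i$, $i_1\le i\le i_2$, be admissible paths with $|n_{i_1}|,|q_{i_1}|\le\delta_1$. Suppose that, in the coordinates $(\tau,n)$,
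\begin{equation}
Z_{i+1}=Z_i+\eps V[Z_i]+R_i,\qquad|R_i|+|R_i'|/v_i\le\delta_1\eps e^{-L_i/2}. \tag{Step}\label{Step}
\end{equation}
Then $|n_i|,|q_i|\le\delta/4$, and
\begin{equation}
\begin{gathered}
\tfrac\eps2(1-e^{-L_i})\le L_{i+1}-L_i\le2\eps(1-e^{-L_i}),\\
v_{i+1}\le(1+2\eps e^{-L_i/2})\,v_i,\qquad v_{i'}\ge v_i/2\quad(i'\ge i).
\end{gathered}\tag{Length}\label{Length}
\end{equation}
\end{proposition}

\begin{proof}
Write $L=L_i(t)$ and $\mathfrak n=\sup_{[t,T]}|n_i|$. By (a),
$$\kappa_j(\tau(T))\exp\Big(-\int_{\tau(t)}^{\tau(T)}\omega_j(\gamma')\Big)=e^{-L}\kappa_j(\tau(t)).$$
The integrals of $\omega_j$ along $Z_i$ and along $\gamma$ differ by $O((1+L)\mathfrak n)$. Hence
$$V=e^{-L}\partial_\tau+O(e^{-L/2}\mathfrak n),\qquad V'=e^{-L}\mathcal BZ_i'+O(e^{-L/2}\mathfrak n\,v_i).$$
Inserting this in \eqref{Step} gives
\begin{equation}
\begin{gathered}
v_{i+1}/v_i=1+\eps e^{-L}+O(\delta\eps e^{-L/2}),\\
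q_{i+1}=\big(1-\eps e^{-L}(1-\bb+O(\delta))\big)q_i+O\big(\eps e^{-L/2}(\mathfrak n+\delta_1)\big),\\
n_{i+1}=n_i+O\big(\eps e^{-L/2}(\mathfrak n+\delta_1)\big),\qquad n_{i+1}(T)=(1-\eps)n_i(T)+O(\eps\delta_1).
\end{gathered}\tag{Rec}\label{Rec}
\end{equation}
The first line gives the upper bound for $v_{i+1}$. Multiplied by $v_i$ and integrated over $[t,T]$, it gives the bounds for $L_{i+1}-L_i$. It also shows that $v_i(t)$ increases with $i$ while $L_i(t)\le1$. Afterwards $L_i$ gains at least $\eps/4$ per step, so the total relative loss in $v_i$ is $O(\delta)$. This proves \eqref{Length}.

The last relation in \eqref{Rec} gives $|n_i(T)|\le C\delta_1$. Let $m(L)$ be the supremum of $|n_i(t)|+|q_i(t)|$ over all $(i,t)$ with $L_i(t)\le L$. Recall that $L_i(t)$ increases with $i$. For $L_i(t)\le L_0\le1$ we have $\mathfrak n\le C\delta_1+L_0m(L_0)$. Since $\bb<1$, the recursion for $q$ is damped in this range, and $m(L_0)\le C\delta_1+CL_0m(L_0)$. Fix $L_0$ so small that $m(L_0)\le C\delta_1$. Beyond $L_0$ we have $\eps\le C(L_{i+1}-L_i)$, so summing \eqref{Rec} at fixed $t$ gives
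$$m(L)\le C\delta_1+C\int_{L_0}^Le^{-l/2}(m(l)+\delta_1)\,dl .$$
By Gr\"onwall's inequality $m\le C\delta_1$, which is at most $\delta/4$ for small $\delta_1$.
\end{proof}

\section{A priori estimates for \eqref{Doi}}\label{Apriori}

The remaining parameters are chosen in the following order: an angular width $w$, a large strain rate $\Lambda$, a base flow $U$, a large $M$, a small $\eps$, and finally $T\le\eps^2/\Lambda$. We put $i_1=\lceil\log_2(1/\eps)\rceil$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $\eta,k,\rho,w,U$. They never depend on $M,\eps,T$, on the scale indices, or on the number of layers.

\subsection{Lagrangian form of the stress}

Let $\Phi'=A\Phi$, with $\Phi(t)$ in a fixed compact subset of $SL_2$. Let $g$ solve
$$\partial_tg+\partial_\theta((m^\perp\cdot Am)g)=k\partial_\theta^2g,\qquad g(0)=\Phi(0)_*g^0 .$$

\begin{lemma}\label{Lag}
We have $g=\Phi_*\tilde g$, with $\tilde g=g^0+O(T)$ in every $C^l(\mathbb{S}^1)$. If the history of $\Phi$ is varied by $\Phi E$ while $A(t)$ is held fixed, the variation of $S(g,A)(t)$ is
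$$\mathcal N[E](t)=\mathcal N^0(t)E(t)+\int_0^t\mathcal N^1(t,s)E(s)\,ds,\qquad|\mathcal N^0|+|\mathcal N^1|\lesssim1+|D(t)|.$$
Here $\mathcal N^0E=\frac d{d\epsilon}S((\Phi e^{\epsilon E})_*\tilde g,A)|_{\epsilon=0}$. The variation of $g(t)$ is $O(\sup_{[0,t]}|E|)$ in every $C^l$. For two histories, the tensors $\M(g)$ differ by $O(\sup_{[0,t]}|\Phi-\bar\Phi|)$, and the kernels $\mathcal N^0,\mathcal N^1$ differ by
$$O\Big((1+|D(t)|)\sup_{[0,t]}|\Phi-\bar\Phi|+|D(t)-\bar D(t)|\Big).$$
\end{lemma}

\begin{proof}
The push-forward removes the drift:
$$\partial_t\tilde g=k\,\partial_\theta\big(\ell\,\partial_\theta(\ell\tilde g)\big),\qquad\ell=|\Phi m|^2,\qquad\tilde g(0)=g^0 .$$
This equation is uniformly parabolic, and its coefficients are smooth in $(\theta,\Phi)$. Energy estimates in $H^l(\mathbb{S}^1)$ bound $\tilde g$ and the propagator, and no time derivative of $\Phi$ enters. Duhamel's formula writes the variation of $\tilde g$ as a time integral of $E$ against a bounded kernel. The same formula shows that $\tilde g$ and the kernel are Lipschitz in $\sup|\Phi-\bar\Phi|$. Since $S$ is affine in $g$ and in $D$, the claims follow.
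\end{proof}

\subsection{Initial data and bootstrap bounds}

Choose $G_0\in SL_2$ with $Z(G_0)=\gamma(0)$, and a trace-free $A_*$ with $\frac d{dt}Z(e^{tA_*}G_0)|_{t=0}=\gamma'(0)$. Let $U$ be smooth, odd and divergence-free, with $\nabla U=A_*$ on a ball $|x|\le r_*$ and $\Lambda|U|\le\epsilon_0/2$. Put $h=-\dv(\M((G_0)_*g^0)\nabla U)$, which vanishes on that ball.

Let $K=(K_i)$ be a finite family of real even trigonometric polynomials with values in $\mathfrak{sl}_2$. Define
$$G(a)=G_0\,e^{K_0(a)}e^{K_1(a)}\cdots,\qquad G_i=G_0\,e^{K_0(0)}\cdots e^{K_{i-1}(0)},\qquad f_0(a)=G(a)_*g^0 .$$
Let $u_0$ be the divergence-free, mean-zero solution of the coercive linear Stokes problem
\begin{equation}
-\dv S(f_0,\nabla u_0)+\nabla p_0=\Lambda h. \tag{Data}\label{Data}
\end{equation}
These data are smooth, and $u_0$ is odd. Suppose the solution of \eqref{Doi} is smooth on $[0,T]$. Its flow $x(a,t)$ fixes $a=0$. In Lagrangian coordinates set
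$$A=\nabla u\circ x,\qquad B=A-\Lambda\nabla U(a),\qquad\Phi=(\nabla_ax)G,\qquad H=G\Phi^{-1},\qquad E_d=\Phi^{-1}\partial_d\Phi,$$
where $d=1,2$. Then $\Phi'=A\Phi$, and along each trajectory $f$ is the function $g$ of Lemma \ref{Lag}. The mean of $B$ is zero.

Let $\Pi_i$ be a smooth dyadic Fourier cutoff in $a$, with radial symbol equal to $1$ for $|\xi|\le2^i$ and to $0$ for $|\xi|\ge\frac542^i$. The \emph{background at scale $i\ge0$} is
$$B_i(t)=(\Pi_iB)(0,t),\qquad A_i=\Lambda A_*+B_i,\qquad\Phi_i'=A_i\Phi_i,\quad\Phi_i(0)=G_i,\qquad Z_i=Z(\Phi_i).$$
We write $\tau_i,n_i,q_i,v_i,L_i$ for the quantities attached to the path $Z_i$. We write $\M_i,\mathcal N_i$ for the tensors of Lemma \ref{Lag} attached to $\Phi_i$, and $H_i=G_i\Phi_i^{-1}$.

Let $\mathcal A_l=\{2^{-l}\le|a|<2^{1-l}\}$ for $l\ge1$, and $\mathcal A_0=\{|a|\ge1\}$. We use the norms
$$\norm\phi_{(i)}=2^{-i/2}\norm{\min(1,2^i|a|)\,\phi}_{L^4(\T^2)},\qquad[\phi]_l=2^{-l/2}\norm\phi_{L^4(\mathcal A_l)} .$$
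By H\"older's inequality,
\begin{equation}
[\phi]_i\lesssim\norm\phi_{(i)}\lesssim\sum_l2^{-|i-l|/2}[\phi]_l,\qquad|(\Pi_{i+1}-\Pi_i)\phi(0)|\lesssim\norm{\nabla\phi}_{(i)}. \tag{Norms}\label{Norms}
\end{equation}
The weights $\min(1,2^i|a|)^4$ satisfy Muckenhoupt's condition $A_4$ uniformly in $i$. So a smooth $0$-homogeneous multiplier is bounded for $\norm\cdot_{(i)}$, with a bound given by finitely many angular derivatives of its symbol \cite[Ch.~V]{St}.

A parameter $y\ge0$ records how many layers are switched on. Put $\chi_i=\min(1,(y-i)_+)$ for $i\ge i_1$, $\chi_i=0$ for $i<i_1$, and
$$\eps_i(t)=\eps\,\min\big(1,2^{(y-i)/8}\big)\,e^{-0.8L_i(t)} .$$
The bootstrap bounds, for all $i\ge0$ and $t\in[0,T]$, are
\begin{equation}
\begin{gathered}
Z_i\text{ is admissible},\qquad v_i\ge\Lambda/10,\qquad v_0\le2\Lambda,\\
|\log_2(v_{i+1}/v_i)|\le\tfrac1{100},\qquad|L_{i+1}-L_i|\le\tfrac1{100},\qquad\norm{\nabla B}_{(i)}\le M\eps_iv_i .
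\end{gathered}\tag{H}\label{H}
\end{equation}
Under \eqref{H} the $\Phi_i$ are bounded, and the symmetric part of $A_i$ has size comparable to $v_i$.

\subsection{The frozen system}

Consider the following system for a trace-free matrix field $\tilde B$, a scalar $\tilde p$ and $\mathfrak{sl}_2$-valued $\tilde E_1,\tilde E_2$:
\begin{equation}
\begin{gathered}
\sum_d(\partial_d\tilde B)(H_i^Te_d)^\perp=F_1,\qquad
\sum_d\big(\M_i\partial_d\tilde B+\mathcal N_i[\tilde E_d]\big)H_i^Te_d-H_i^T\nabla\tilde p=F_2,\\
\tilde E_d'=\Phi_i^{-1}(\partial_d\tilde B)\Phi_i+F_{3,d}.
\end{gathered}\tag{Fr$_i$}\label{Fr}
\end{equation}
In this display $e_1,e_2$ are the coordinate vectors. The coefficients do not depend on $a$.

For a frequency $\xi\ne0$, define $\alpha=\alpha_i(\xi)$ modulo $\pi$ by $e_\alpha^\perp\parallel G_i^T\xi$, and let $\mathsf N_\alpha=\Phi_iN_\alpha\Phi_i^{-1}$. Then $H_i^T\xi\parallel(\Phi_ie_\alpha)^\perp$. So the first equation with $F_1=0$ says that $\hat{\tilde B}(\xi)$ is a multiple of $\mathsf N_\alpha$. The plane wave
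$$\tilde E=\nabla(\Gamma N_\alpha e^{\ii\xi\cdot a}),\qquad\tilde B=\Gamma'\mathsf N_\alpha e^{\ii\xi\cdot a}$$
solves \eqref{Fr} with $F=0$ and a suitable pressure exactly when $(\Gamma'\M_i\mathsf N_\alpha+\mathcal N_i[\Gamma N_\alpha]):\mathsf N_\alpha=0$. By Lemma \ref{Lag} and \eqref{Layer}, and since $v_i\ge\Lambda/10$ and $T\le1/\Lambda$, this condition has the form
\begin{equation}
\Gamma'=\tilde\omega_\alpha\Gamma+\int_0^t\mathsf k_\alpha(t,s)\Gamma(s)\,ds,\qquad\tilde\omega_\alpha=\omega_\alpha(Z_i')+O(v_i/\Lambda). \tag{Amp}\label{Amp}
\end{equation}
The kernel $\mathsf k_\alpha$, and all $\alpha$-derivatives of $\tilde\omega_\alpha$ and $\mathsf k_\alpha$, are $O(v_i(t))$. The constants in \eqref{Amp} and in the next lemma do not depend on $w$, $\Lambda$ or $U$.

\begin{lemma}\label{Frozen}
Assume \eqref{H}, with $\delta$, $w$ and $1/\Lambda$ small.
\begin{enumerate}
\item[(a)] For $|\alpha-\alpha_j|\le w$, the solution $\Gamma_\alpha$ of \eqref{Amp} with $\Gamma_\alpha(0)=1$ is positive, and $\ell_\alpha=\Gamma_\alpha'/\Gamma_\alpha$ satisfies
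$$\ell_\alpha=\omega_\alpha(Z_i')+O(v_i/\Lambda),\qquad|\partial_\alpha^l\ell_\alpha|\le C_lv_i,\qquad\Big|\partial_\alpha^l\frac{\Gamma_\alpha(t)}{\Gamma_\alpha(T)}\Big|\le C_l(1+L_i)^le^{-0.9L_i}.$$
\item[(b)] Every smooth solution of \eqref{Fr} satisfies
\begin{gather*}
\|\tilde E(t)\|_{(i)}\lesssim e^{1.3(\tau_i(t)-\tau_i(0))}\|\tilde E(0)\|_{(i)}+\int_0^te^{1.3(\tau_i(t)-\tau_i(s))}\norm{(F_1,F_2,F_3)(s)}_{(i)}ds,\\
\|\nabla\tilde B(t)\|_{(i)}\lesssim v_i(t)\sup_{s\le t}\|\tilde E(s)\|_{(i)}+\norm{(F_1,F_2)(t)}_{(i)} .
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As long as $\Gamma_\alpha>0$,
$$\ell_\alpha(t)=\tilde\omega_\alpha(t)+\int_0^t\mathsf k_\alpha(t,s)\exp\Big(-\int_s^t\ell_\alpha\Big)ds .$$
While the first bound in (a) holds, \eqref{Rate} gives $\int_s^t\ell_\alpha\ge0.9(\tau_i(t)-\tau_i(s))-C$. The memory term is then $O(Tv_i)$, so the bound persists on $[0,T]$. Now differentiate $l$ times in $\alpha$. The only term on the right containing $\partial_\alpha^l\ell_\alpha$ is at most $CTv_i\sup(|\partial_\alpha^l\ell_\alpha|/v_i)$, with $C$ independent of $l$, and it is absorbed. The last bound follows from $\Gamma_\alpha(t)/\Gamma_\alpha(T)=\exp(-\int_t^T\ell_\alpha)$.

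(b) Since $\M_i\mathsf N_\alpha:\mathsf N_\alpha\gtrsim1$, the first two equations express $\nabla\tilde B$ through smooth $0$-homogeneous multipliers applied to $F_1$, $F_2$ and $\mathcal N_i[\tilde E]$. This gives the second estimate. It also turns the third equation into a Volterra equation for $\hat{\tilde E}(\xi)$.

Start the homogeneous Volterra equation at time $s$, with value $E^0$ and zero history. Its solution is $E^0_d+\Gamma N_\alpha\xi_d/|\xi|$, where $\Gamma(s)=0$ and $\Gamma$ solves \eqref{Amp} with a forcing term $O(v_i|E^0|)$. By \eqref{Rate}, $\exp\int_s^t\tilde\omega_\alpha\lesssim e^{1.25(\tau_i(t)-\tau_i(s))}$ for every $\alpha$. Use Duhamel's formula in the norm $\sup_te^{-1.3(\tau_i(t)-\tau_i(s))}|\Gamma(t)|$. The memory term carries a factor $T$ and is absorbed, so this norm is $O(|E^0|)$. Each angular derivative of $\Gamma$ solves the same equation, forced by $O(v_i)$ times $E^0$ and the lower derivatives. Hence it obeys the same bound. The solution operator is thus a multiplier of norm $O(e^{1.3(\tau_i(t)-\tau_i(s))})$, and the first estimate follows by superposition.
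\end{proof}

\subsection{The layers}

Fix nonnegative smooth bumps supported in $[\frac32,2]$ and in $[-1,1]$. For $i\ge i_1$, let $\zeta_{ij}(\xi)$ be the product of the first at $2^{-i}|\xi|$ and the second at $(\alpha_i(\xi)-\alpha_j)/w$, normalized so that $\sum_{\xi\in\mathbb{Z}^2}\zeta_{ij}=1$. With $\alpha=\alpha_i(\xi)$, and $\Gamma_\alpha$ computed on the background $i$, the $i$-th \emph{layer} is
\begin{equation}
K^{(i)}(a,t)=\eps\chi_i\sum_{j=1}^4\kappa_j(Z_i(T))\sum_\xi\zeta_{ij}(\xi)\frac{\Gamma_\alpha(t)}{\Gamma_\alpha(T)}N_\alpha e^{\ii\xi\cdot a},\qquad B^{(i)}=\Phi_i\,\partial_tK^{(i)}\,\Phi_i^{-1}. \tag{K}\label{K}
\end{equation}
For $i<i_1$ we set $K^{(i)}=0$. Each layer is real and even. With a suitable pressure $p^{(i)}$, the triple $(B^{(i)},p^{(i)},\nabla K^{(i)})$ solves \eqref{Fr} with $F=0$. Lemma \ref{Frozen}(a) and Poisson summation give, for all $l,l'$,
\begin{equation}
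|\nabla^lK^{(i)}|+v_i^{-1}|\nabla^l(B^{(i)},p^{(i)})|\lesssim_{l,l'}2^{il}\eps_i\,(1+2^i|a|)^{-l'} . \tag{Size}\label{Size}
\end{equation}
Also $(\Pi_{i+1}-\Pi_i)B^{(l)}$ equals $B^{(i)}$ if $l=i$, and vanishes otherwise.

The layers depend on the solution, and hence on $K$. We put $\mathcal F(y,K)=(K^{(i)}(\cdot,0))_i$. The rest of this section proves the following statement.

\begin{proposition}\label{Closing}
The parameters can be chosen, independently of $y$, so that the following holds. If \eqref{H} holds and $K=\mathcal F(y,K)$, then
$$|n_i|,|q_i|\le\tfrac\delta2,\qquad v_i\ge\tfrac\Lambda5,\qquad v_0\le\tfrac{3}2\Lambda,$$
and the last three bounds in \eqref{H} hold with half their right sides. Moreover \eqref{Length} holds for the paths $Z_i$ with $i_1\le i\le\lfloor y\rfloor$.
\end{proposition}

\subsection{Slow variation of the coefficients}

The function $\eps_i$ increases in $t$. By \eqref{H} we have $L_i\le1+i/100$, and
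\begin{equation}
\begin{gathered}
\eps_l\le2^{|l-i|/7}\eps_i,\qquad v_l\le2^{|l-i|/100}v_i,\\
\int_0^t\eps_iv_i\,ds\lesssim\eps_i(t),\qquad\eps_i^2v_i\gtrsim2^{-i/3}\eps^2\Lambda .
\end{gathered}\tag{Slow}\label{Slow}
\end{equation}
The matrix $\Psi_i=\Phi_i^{-1}\Phi_{i+1}$ solves
\begin{equation}
\Psi_i'=\Phi_i^{-1}(B_{i+1}-B_i)\Phi_i\,\Psi_i,\qquad\Psi_i(0)=e^{K_i(0)} . \tag{Psi}\label{Psi}
\end{equation}
By \eqref{Norms}, $|B_{i+1}-B_i|\lesssim M\eps_iv_i$, and by \eqref{Size}, $|K_i|\lesssim\eps_i(0)$. Since $Z_{i+1}$ is a smooth function of $Z_i$ and $\Psi_i$, we obtain
\begin{equation}
|\Phi_{i+1}-\Phi_i|+|Z_{i+1}-Z_i|+v_i^{-1}|Z_{i+1}'-Z_i'|\lesssim M\eps_i . \tag{Crude}\label{Crude}
\end{equation}

Next we look at $t=0$. On $\mathcal A_l$, \eqref{Size} gives $|K_{l'}(a)-K_{l'}(0)|\lesssim2^{l'-l}\eps_{l'}(0)$ for $l'<l$, and $|K_{l'}(a)|\lesssim2^{l-l'}\eps_{l'}(0)$ for $l'\ge l$. A product of the factors with indices from $l'$ to $l$ has norm at most $e^{C\eps(l-l'+1)}$. Telescoping gives $|G-G_l|\lesssim\eps_l(0)$ on $\mathcal A_l$.

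Furthermore, $G^{-1}\nabla G$ is the sum over $l'$ of $e^{-K_{l'}}\nabla e^{K_{l'}}$, conjugated by the product of the later factors. On $\mathcal A_l$ that product is $I+O(2^{|l-l'|/6}\eps_l(0))$, while $[\nabla K_{l'}]_l\lesssim2^{-|l-l'|}\eps_{l'}(0)$. Hence
\begin{equation}
\Big[E(0)-\sum_{l'}\nabla K_{l'}\Big]_l\lesssim\eps_l(0)^2,\qquad[E(0)]_l\lesssim\eps_l(0). \tag{Init}\label{Init}
\end{equation}

By Morrey's inequality, the oscillation of $B$ on $\mathcal A_l\cup\mathcal A_{l+1}$ is $O(M\eps_lv_l)$. The kernel of $\Pi_l$ has integral one, and its mass on $\mathcal A_{l'}$ is $O(4^{-|l-l'|})$. So $|B-B_l|\lesssim M\eps_lv_l$ on $\mathcal A_l$. We integrate
$$(\Phi_l^{-1}\Phi)'=\Phi_l^{-1}(A-A_l)\Phi,\qquad E_d'=\Phi^{-1}(\partial_dA)\Phi$$
in time. The base flow contributes $O(\Lambda T)=O(\eps^2)$, and only on $|a|\ge r_*$. Together with \eqref{Crude}, this yields, for all $i$ and $l$,
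\begin{equation}
|\Phi-\Phi_i|+|H-H_i|+v_i^{-1}|B-B_i|\lesssim M2^{|l-i|/6}\eps_i\ \text{ on }\mathcal A_l,\qquad[E]_l\lesssim M\eps_l . \tag{Close}\label{Close}
\end{equation}
The first bound also holds with $\Phi_l,H_l,B_l$ in place of $\Phi,H,B$. In particular $\Phi$ is bounded and the flow is uniformly bi-Lipschitz.

On $|a|\ge r_*$ the tails of the $K_i$ are $O(\eps^2)$ in $C^1$, because $2^{-i_1}\le\eps$. Also $|A|$ and $\norm{\nabla A}_{L^4}$ are $O(\Lambda)$ there. Consequently
\begin{equation}
\sup_{|a|\ge r_*}\big(|H-I|+|\Phi-G_0|\big)+\norm E_{L^4(|a|\ge r_*)}+\sup|x(a,t)-a|\lesssim\eps^2 . \tag{Out}\label{Out}
\end{equation}

\subsection{Control of inertia}

Let $\mathbb{P}$ be the Leray projection, and put $F_0=\mathbb{P}(\partial_tu+u\cdot\nabla u+\Lambda h)$. By \eqref{Data}, $F_0(0)=0$. We estimate $F_0$ through the equation for the time derivative, in the spirit of Hoff \cite{Ho}.

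\begin{lemma}\label{Inertia}
If $T$ is small, independently of $y$, then $\norm{F_0(t)}_{L^4}\le\eps^2\Lambda$ on $[0,T]$.
\end{lemma}

\begin{proof}
By \eqref{Close} and Lemma \ref{Lag},
$$|\nabla u|\lesssim\Lambda|x|^{-1/100},\qquad|u|\lesssim\Lambda|x|^{99/100},\qquad[\nabla A]_l\lesssim\Lambda2^{l/100},\qquad[\nabla f]_l\lesssim1 .$$
Summing over annuli, $u\cdot\nabla u$ is bounded in $W^{1,4}$. The moments of $\partial_tf$ are $O(1+|\nabla u|+|u||\nabla f|)$. So $R=(\partial_t\M(f))\nabla u+\partial_t\sigma_E$ is bounded in $L^4$. These bounds are uniform in $t$, $y$ and $T$. The field $z=\partial_tu$ is divergence-free and solves
$$\partial_tz-\mu_0\Delta z+\nabla\partial_tp=\dv\Sigma,\qquad\Sigma=\big(\M(f)-\M(\tfrac1{2\pi})\big)\nabla z-u\otimes z-z\otimes u+R .$$
Its initial value $z(0)=-\mathbb{P}(\Lambda h+u_0\cdot\nabla u_0)$ is bounded in $W^{1,4}$. Maximal regularity for the heat equation and Duhamel's formula give
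\begin{gather*}
\norm{\nabla z}_{L^4_tL^4_x}\le C_0\mu_0^{-1}\norm\Sigma_{L^4_tL^4_x}+C\norm{z(0)}_{W^{1,4}},\\
\norm{z(t)-z(0)}_{L^4}\le CT^{1/4}\big(\norm\Sigma_{L^4_tL^4_x}+\norm{z(0)}_{W^{1,4}}\big),
\end{gather*}
with $C_0$ absolute. By \eqref{Metric} and Lemma \ref{Lag}, $|\M(f)-\M(\frac1{2\pi})|\le C\mu_0\beta+O(T)$ with $C$ absolute. For small $\rho$ and $T$, the terms of $\Sigma$ containing $z$ are therefore absorbed, and $\Sigma$ and $\nabla z$ are bounded in $L^4_tL^4_x$. Then $\partial_t(u\cdot\nabla u)=z\cdot\nabla u+u\cdot\nabla z$ is bounded there too. Hence $\norm{F_0(t)}_{L^4}\le C_{\Lambda,U}T^{1/4}$.
\end{proof}

\subsection{Control of the remainder and proof of Proposition \ref{Closing}}

We write the identity $\operatorname{curl}\nabla u=0$ and the momentum equation in Lagrangian coordinates, with $\nabla_x=H^T\nabla_a$. We absorb the gradient part of $\partial_tu+u\cdot\nabla u+\Lambda h$ in $p$. Then $(B,p,E)$ solves \eqref{Fr} with the frozen coefficients replaced by the true ones $H,\Phi,\M(f),\mathcal N$. Here we evaluate $\mathcal N$ with the matrix $B+\Lambda A_*$ in place of $A$.

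Apart from $F_0\circ x$, the forcing terms come from the base flow. By the definition of $h$, those in the first two equations are bounded by $\Lambda$ times the quantities in \eqref{Out}, plus $O(\Lambda T)$. The one in the third equation is $\Lambda\Phi^{-1}(\partial_d\nabla U)\Phi$. So the true forcing terms $F^{\rm tr}$ satisfy
\begin{equation}
\norm{(F_1^{\rm tr},F_2^{\rm tr})}_{L^4}\lesssim\eps^2\Lambda,\qquad\norm{F_3^{\rm tr}}_{L^4}\lesssim\Lambda . \tag{Force}\label{Force}
\end{equation}
The second equation then gives $[\nabla p]_l\lesssim M\eps_lv_l$.

Define the remainders
$$\tilde B=B-\sum_lB^{(l)},\qquad\tilde p=p-\sum_lp^{(l)},\qquad\tilde E=E-\sum_l\nabla K^{(l)} .$$
For each fixed $i$ they solve \eqref{Fr}, with three kinds of forcing.
\begin{enumerate}
\item The difference between the $i$-th and the true coefficients, applied to $(\nabla B,\nabla p,E)$. By \eqref{Close}, \eqref{Slow} and Lemma \ref{Lag}, its $[\cdot]_l$ norm is $O(M^22^{|l-i|/3}\eps_i^2v_i)$. By \eqref{Norms}, its $\norm\cdot_{(i)}$ norm is $O(M^2\eps_i^2v_i)$.
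\item The difference between the $i$-th and the $l$-th coefficients, applied to the $l$-th layer and summed over $l$. By \eqref{Size},
\begin{equation}
v_l\|\nabla K^{(l)}\|_{(i)}+\|\nabla(B^{(l)},p^{(l)})\|_{(i)}\lesssim2^{-|l-i|/2}\eps_lv_l . \tag{Lin}\label{Lin}
\end{equation}
So the sum is again $O(M^2\eps_i^2v_i)$.
\item The terms \eqref{Force}. We have $\norm\cdot_{(i)}\le2^{-i/2}\norm\cdot_{L^4}$, so by \eqref{Slow} the first two are $O(\eps_i^2v_i)$. The third contributes $O(e^{1.3L_i(0)}2^{-i/2}\Lambda T)=O(\eps_i^2)$ to the first estimate of Lemma \ref{Frozen}(b).
\end{enumerate}
By \eqref{Init}, $\|\tilde E(0)\|_{(i)}\lesssim\eps_i(0)^2$. The function $\eps_i^2$ grows like $e^{1.6\tau_i}$, and $1.6>1.3$. Lemma \ref{Frozen}(b) therefore gives
\begin{equation}
\|\tilde E\|_{(i)}+v_i^{-1}\|\nabla\tilde B\|_{(i)}\lesssim M^2\eps_i^2 . \tag{Rem}\label{Rem}
\end{equation}
With \eqref{Lin} this yields $\norm{\nabla B}_{(i)}\le(C_1+CM^2\eps)\eps_iv_i$, where $C_1$ is independent of $M$. We take $M=4C_1$ and $\eps$ small. This improves the last bound in \eqref{H}. The two bounds before it improve by \eqref{Crude}.

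It remains to control the paths. By \eqref{Norms} and \eqref{Rem},
$$B_{i+1}-B_i=B^{(i)}(0,t)+O(M^2\eps_i^2v_i).$$
Inserting this in \eqref{Psi}, and using $K_i=K^{(i)}(\cdot,0)$, gives
$$\Psi_i=I+K^{(i)}(0,t)+O(M^2\eps_i^2),\qquad\Psi_i'=\partial_tK^{(i)}(0,t)+O(M^2\eps_i^2v_i).$$
Thus, up to errors of these sizes, $Z_{i+1}-Z_i$ and its derivative are obtained from \eqref{K} at $a=0$ by replacing $N_\alpha$ with $X_\alpha(Z_i)$. On the support of $\zeta_{ij}$ we have $X_\alpha=X_j+O(w)$ in $C^1$. By Lemma \ref{Frozen}(a) we also have $\ell_\alpha=\omega_j(Z_i')+O((w+\Lambda^{-1})v_i)$. For $i_1\le i<\lfloor y\rfloor$ we get $Z_{i+1}=Z_i+\eps V[Z_i]+R_i$ with
$$|R_i|+|R_i'|/v_i\le\big(C_2(w+\Lambda^{-1})+CM^2\eps\big)\eps e^{-L_i/2},$$
where $C_2$ is independent of $w,\Lambda,U$. Our order of choice makes the bracket smaller than $\delta_1$. This is \eqref{Step}.

Since $B$ has mean zero, $|B_0|\lesssim M\eps\Lambda$. So $Z_0=\gamma(0)+O(\eps^2)$ and $Z_0'=\Lambda(\gamma'(0)+O(M\eps))$. By \eqref{Crude}, the first $i_1$ steps change $n$, $q$ and $\log v$ by $O(M\eps i_1)$, which tends to $0$ with $\eps$. Proposition \ref{Stab} then applies for $i_1\le i\le\lfloor y\rfloor$. All later steps together change $n$, $q$ and $\log v$ by $O(M\eps)$, because $\eps_i\le\eps2^{(y-i)/8}$. This proves Proposition \ref{Closing}. \qed

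\section{Construction of the singular solution}\label{Constr}

\subsection{Local well-posedness}

\begin{lemma}\label{Local}
Smooth data with $f_0\ge0$ have a unique smooth solution on a maximal time interval, and it depends continuously on the data. Fix $p>2$. On a bounded interval, all Sobolev norms of the solution are controlled by the data and by
$$\Theta=\sup_t\big(\norm{\nabla u}_{L^\infty}+\norm f_{W^{1,p}(\T^2;L^2_\theta)}\big).$$
Strong solutions are unique.
\end{lemma}

\begin{proof}
Let $s\ge3$ and $1/p+1/p'=1/2$, and regard $f$ as $L^2_\theta$-valued. As in \cite{La}, the top-order viscous term has a good sign, because $\M(f)A:A\ge2|D|^2$. We use the commutator estimate
$$\norm{[\nabla^s,\phi]\psi}_{L^2}\lesssim\norm\phi_{H^s}\norm\psi_{L^\infty}+\norm{\nabla\phi}_{L^p}\norm\psi_{W^{s-1,p'}}$$
and its analogue for the transport term. In the equation for $f$ we integrate the drift by parts against the $\theta$-diffusion. This gives
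\begin{gather*}
\tfrac d{dt}\norm u_{H^s}^2+\norm{\nabla u}_{H^s}^2\le C_\Theta\big(\norm f_{H^s}^2+\norm u_{W^{s,p'}}^2\big),\\
\tfrac d{dt}\norm f_{H^s}^2\le C_\Theta\big(\norm f_{H^s}^2+\norm u_{H^{s+1}}^2\big).
\end{gather*}
The $W^{s,p'}$ norm is absorbed by interpolation. Adding a small multiple of the second inequality to the first bounds all $H^s$ norms. Smoothness in $\theta$ follows from the linear equation along trajectories.

For the difference $(\delta u,\delta f)$ of two strong solutions we have
\begin{gather*}
\tfrac d{dt}\norm{\delta u}_{L^2}^2+\norm{\nabla\delta u}_{L^2}^2\le C(1+\norm{\nabla u}_{L^\infty}^2)\big(\norm{\delta u}_{L^2}^2+\norm{\delta f}_{L^2}^2\big),\\
\tfrac d{dt}\norm{\delta f}_{L^2}^2\le C(1+\norm{\nabla u}_{L^\infty})\norm{\delta f}_{L^2}^2+C\norm{\delta u}_{H^1}\norm{\delta f}_{L^2}.
\end{gather*}
The term $\delta u\cdot\nabla f$ is estimated by $\nabla f\in L^r$ and $H^1\subset L^{2r/(r-2)}$. Gr\"onwall's inequality gives uniqueness. Interpolation with the $H^s$ bounds gives continuous dependence.

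For existence, solve alternately the linear Fokker--Planck equation with the previous velocity, which preserves $f\ge0$, and the linear Stokes system with the resulting viscosity and the previous transport field. On a short interval the same estimates bound the iterates in $H^s$ and make them converge in $L^2$.
\end{proof}

\subsection{Solutions with finitely many layers}

\begin{proposition}\label{Finite}
If $T$ is small, then for every integer $N>i_1$ there is $K$ such that the solution is smooth on $[0,T]$, satisfies \eqref{H} with $y=N$, and $K=\mathcal F(N,K)$.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the finite-dimensional space of families $(K_i)_{i_1\le i<N}$ of degree at most $2^{N+1}$. Let $\mathcal O'\subset[0,N]\times\mathcal K$ be the set where the solution is smooth on $[0,T]$ and \eqref{H} holds. Let $\mathcal O$ be its relative interior. The map $\mathcal F:\mathcal O'\to\mathcal K$ is continuous. Let $\mathcal S$ be the set of $(y,K)\in\mathcal O'$ with $K=\mathcal F(y,K)$.

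We claim that $\mathcal S\subset\mathcal O$. At a point of $\mathcal S$, Proposition \ref{Closing} gives \eqref{H} with a margin. For nearby data the solutions are smooth, with uniform bounds. So $Z_i$ converges in $C^1$ as $i\to\infty$, and $\norm{\nabla B}_{(i)}=O(2^{-i/2})=o(\eps_iv_i)$, both uniformly. Only finitely many conditions remain, and they are stable by continuity.

The set $\mathcal S$ is compact. Indeed, $K$ is bounded on it by \eqref{Size}. Since $\eps_l\le\eps2^{(N-l)/8}$, \eqref{Crude} and \eqref{Close} bound $\norm{\nabla u}_{L^\infty}$ and $\norm{\nabla f}_{L^{11/5}}$ by a constant depending on $N$. By Lemma \ref{Local}, a limit of points of $\mathcal S$ has a smooth solution on $[0,T]$. The bounds \eqref{H} and the fixed point equation pass to the limit.

By homotopy invariance, the Brouwer degree of $K\mapsto K-\mathcal F(y,K)$ on the slice $\mathcal O_y$ does not depend on $y$. At $y=0$ we have $\mathcal F=0$. For $K=0$ the data are $u_0=\Lambda U$ and $f_0=(G_0)_*g^0$, so $B=O(t)$ in $C^2$. Hence $(0,0)\in\mathcal S$ if $T$ is small, independently of $N$. The degree is therefore $1$, and there is a fixed point at $y=N$.
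\end{proof}

\subsection{Proof of Theorem \ref{Main}}

Let $(u^N,f^N)$ be the solutions of Proposition \ref{Finite}. Fix $T'<T$, and let $t\le T'$. Since $L_{i_1}(t)\ge\Lambda(T-T')/10$, \eqref{Length} gives
\begin{equation}
L_i(t)\ge\eps i/4-C_{T'},\qquad v_i(t)\le C_{T'}\qquad(i\le N), \tag{Decay}\label{Decay}
\end{equation}
uniformly in $N$. From here on constants may depend on all the fixed parameters. For $i>N$, \eqref{Crude} shows that $L_i$ and $\log v_i$ change by a bounded amount. Thus $\eps_i(t)\le C_{T'}e^{-\eps i/5}$ for all $i$.

Choose $r\in(2,4)$ with $1-2/r<\eps/5$. Since $\norm\phi_{L^r(\mathcal A_l)}\lesssim2^{l(1-2/r)}[\phi]_l$, \eqref{H}, \eqref{Close} and Lemma \ref{Lag} show that
$$\sup_{t\le T'}\Big(\norm{u^N}_{W^{2,r}}+\norm{f^N}_{W^{1,r}(\T^2;C^l)}\Big)\le C_{T',l}.$$
The time derivatives are bounded in $L^r$, by Lemma \ref{Inertia} and the equation for $f$. Along a subsequence, $u^N$, $\nabla u^N$ and $f^N$ converge uniformly on each $[0,T']$. The limit is a strong solution on $[0,T)$, and it is unique by Lemma \ref{Local}.

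By \eqref{Size}, the $f^N_0$ are bounded in $C^\infty$ away from $x=0$. So $f_0$ is smooth there, and so is $u_0$, by elliptic regularity in \eqref{Data}. This proves items 1 and 2.

For item 3, $\Phi$ stays within $O(\rho)$ of a rotation, so $|f-\frac1{2\pi}|\le C\rho+O(T)$ by Lemma \ref{Lag}. Also $\norm{u-\Lambda U}_{L^\infty}\lesssim\norm B_{L^4}+\Lambda\eps^2\lesssim M\eps\Lambda$. So item 3 holds for small $\rho$, $\eps$ and $T$.

For item 4, note that $A_{i'}\to\nabla u^N(0,\cdot)$ as $i'\to\infty$. By \eqref{Length} and \eqref{Crude}, $|D^N(0,s)|\ge c'v_i(s)$ for $i_1\le i\le N$, with a fixed $c'>0$. Therefore
$$\int_0^t|D^N(0,s)|\,ds\ge c'\big(L_i(0)-L_i(t)\big).$$
Again by \eqref{Length}, $L_i(t)\le3\Lambda(T-t)e^{2\eps i}$. For $t$ close to $T$, take
$$i=\Big\lfloor\frac1{2\eps}\log\frac1{3\Lambda(T-t)}\Big\rfloor .$$
Then $L_i(t)\le1$, while \eqref{Decay} gives $L_i(0)\ge\frac18\log\frac1{T-t}-C$. Letting $N\to\infty$ proves item 4 for $t$ near $T$, and enlarging $C$ covers the other times. \qed

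\subsection{Three dimensions}

\begin{corollary}\label{3D}
Consider the Doi model on $\T^3\times\mathbb{S}^2$, with $\sigma_E=3\int(m\otimes m-\frac13I)f\,dm$, $\nu=0$ and any $\eta,k>0$. There is a solution independent of $x_3$, with $\int f\,dm\equiv1$, which has the regularity of Theorem \ref{Main} on $[0,T)$ and satisfies item 4.
\end{corollary}

\begin{proof}
Take $u=(u_1,u_2,0)$ and $f$ independent of $x_3$, with $f$ even in $m_3$. The $(1,3)$ and $(2,3)$ entries of the stress vanish. So the momentum equation is planar, and $\Phi$ acts on $\mathbb{S}^2$ through $\operatorname{diag}(\Phi,1)$.

Fix $\rho$ as before. Replace $g^0$ by a smooth positive probability density on $\mathbb{S}^2$, even in $m_3$ and weakly close to the planar $g^0$ placed on the equator. The form $\M(\Phi_*g^0)A:A$ still defines a metric on the disc, and this metric is $C^\infty$-close to $\mu_0\g$ on $|Z|\le1/2$. The five equations in the proof of Proposition \ref{Loop} have strict signs on the faces of the cube. So they still have a solution, and it is close to a solution of the planar equations. The strict inequalities in (b) and (c) persist.

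Lemmas \ref{Lag} and \ref{Local} hold on $\mathbb{S}^2$ with the same proofs. Apart from item 3, the rest of the argument uses $g^0$ only through Proposition \ref{Loop}, Lemma \ref{Lag}, and the closeness of $\M$ to $\M(\frac1{2\pi})$ on planar matrices.
\end{proof}

\section{Conclusion}

Strong solutions of the Doi model without spatial diffusion can blow up for every $\eta>0$, at uniform concentration and from data uniformly close to equilibrium. The viscous stress dissipates energy, but it destroys the global regularity known for $\eta=0$. The smooth solutions $(u^N,f^N)$ also show that $\int_0^T\norm{\nabla u}_{L^\infty}dt$ admits no a priori bound in terms of the $W^{2,r}\times W^{1,r}$ norm of the data. Our proof needs layers of small amplitude, and this forces $r$ to be close to $2$. Whether $C^\infty$ data can blow up remains open.

\end{document}
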